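\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[hmarginratio={1:1},width=400pt]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\newcommand{\mQ}{\mathbb Q}\newcommand{\mZ}{\mathbb Z}\newcommand{\mC}{\mathbb C}
\newcommand{\mB}{\mathbb B}\newcommand{\mV}{\mathbb V}
\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}\newcommand{\cN}{\mathcal N}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}\newcommand{\pp}{\mathfrak p}
\newcommand{\la}{\lambda}\newcommand{\ve}{\varepsilon}
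\newcommand{\tI}{\widetilde{\cI}}\newcommand{\tR}{\widetilde{\cR}}
\newcommand{\BMW}{\mathrm{BMW}}\newcommand{\Fl}{\mathrm{Fl}}\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\Add}{Add}\DeclareMathOperator{\Gl}{Gl}

\begin{document}
\title[BMW algebras and Soergel modules]{Birman--Murakami--Wenzl algebras, Kazhdan--Lusztig bases and Soergel modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{BMW algebras, Kazhdan--Lusztig polynomials, categorification, Soergel bimodules, matrix factorizations}

\begin{abstract}
We develop a Kazhdan--Lusztig theory for the Birman--Murakami--Wenzl algebras. We construct a bar invariant basis indexed by Brauer diagrams, and show that its coefficients compute the local intersection cohomology of orbit closures in the flag variety of $\mathrm{GL}_{2n}$. We categorify the algebras by modules over skew polynomial rings, composed as matrix factorizations, and prove the analogue of Soergel's conjecture: the indecomposable objects correspond to our basis. As a consequence its structure constants are positive, with both parameters generic.
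\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
\renewcommand{\thetheorem}{\Alph{theorem}}

By \cite{KL}, \cite{KL2} and \cite{Soergel}, the Hecke algebra of the symmetric group is governed by three closely related objects: the Kazhdan--Lusztig basis, the intersection cohomology of Schubert varieties, and Soergel bimodules. For orthogonal groups, Schur--Weyl duality leads instead to the Brauer algebra and its quantization, the Birman--Murakami--Wenzl algebra $\BMW_n$, \cite{BW}, \cite{Murakami}. Ehrig and Stroppel \cite{ES} tied Brauer algebras and their cyclotomic versions to category $\mathcal O$ and to coideal subalgebras, and pointed to the missing geometry as a main reason why these algebras are less understood than Hecke algebras. In the work that followed, see \cite{BWW}, \cite{GRS}, \cite{BSW}, algebras of Brauer type appear as algebras of natural transformations. In this paper we realize $\BMW_n$ as a Grothendieck ring, and construct analogues of all three objects.

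We view $\BMW_n$ as the skein module over $\mQ(q)[a^{\pm1}]$ of tangles with $2n$ ends. The bar involution switches all crossings and inverts $q$ and $a$, and the operator $g_s$, $1\le s<2n$, adds a crossing at the ends $s,s+1$. For a Brauer diagram $\la$ let $\ell(\la)$ be its number of crossings, and let $\omega$ be the diagram in which any two arcs cross. Let $f_\omega$ be the linear form which kills tangles with fewer than $\ell(\omega)$ crossings and has the value $(-1)^{\ell(\omega)}$ on a minimal tangle lifting $\omega$. On the geometric side we put $V=\mC^n$ and let
\[
H=\mathrm{GL}(V)\ltimes\Hom(V,V^*)\subset \mathrm{GL}(V\oplus V^*)
\]
act on the variety of complete flags. Brauer diagrams index the orbits in an open subset.

\begin{theorem}[see Theorem~\ref{thm:KL}]\label{A}
There are unique linear forms $f_\la$ on $\BMW_n$, with $f_\omega$ as above, such that $f_\la=-f_{s\la}\circ g_s^{-1}$ whenever $\ell(s\la)>\ell(\la)$. For each Brauer diagram $\mu$ there is a unique bar invariant element $C_\mu$ with $f_\la(C_\mu)\in\delta_{\la,\mu}+q\mZ[q]$ for all $\la$. These elements form a basis, and $f_\la(C_\mu)$ is the local intersection cohomology Poincar\'e polynomial of the closure of the orbit $\mu$ along the orbit $\la$.
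\end{theorem}

The polynomials do not involve $a$, but the basis and its structure constants do. We abbreviate
\[
[a;c]=\frac{aq^{-c}-a^{-1}q^{c}}{q-q^{-1}} .
\]
For $a=q^{N-1}$, the value attached to $\mathfrak{so}_N$, this is the quantum integer $[N-1-c]$.

\begin{theorem}[see Theorem~\ref{thm:pos}]\label{B}
The structure constants of $\BMW_n$ in the basis $(C_\mu)$ are polynomials with non-negative integer coefficients in $q$, $q^{-1}$ and the $[a;c]$, $c\ge0$. Rotation of tangles permutes the basis.
\end{theorem}

Both results come from a categorification. In place of the polynomial ring we use the ring $A$ in $2n$ anticommuting variables $\theta_i$, one for each end. The squares $x_i=\theta_i^2$ satisfy $x_i+x_{i+1}=0$ on a cup, like the polynomial generators of the Nazarov--Wenzl algebra in \cite{ES}. For even $N$, every four-valent planar graph defines a matrix factorization of $\sum_i x_i^{N-1}$ over $A$. Let $\cS_n^N$ be the category generated by these under grading shifts, finite direct sums and direct summands. It is monoidal under gluing.

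\begin{theorem}[see Theorems~\ref{thm:main} and~\ref{thm:cat}]\label{C}
There are Cohen--Macaulay $A$-modules $M_\mu$, indexed by Brauer diagrams and independent of $N$, with the following properties for all sufficiently large even $N$.
\begin{enumerate}
\item Up to grading shift, the $M_\mu$ are the indecomposable objects of $\cS^N_n$.
\item The split Grothendieck ring of $\cS^N_n$, tensored with $\mQ(q)$, is $\BMW_n$ at $a=q^{N-1}$.
\item The class of $M_\mu$ is $q^{\ell(\mu)}C_\mu$.
\end{enumerate}
\end{theorem}

The link between the two sides is a functor $\mV$ which takes the vectors annihilated by the odd elementary symmetric polynomials of odd degree. It sends $M_\mu$ to an equivariant intersection cohomology group. Adding a vertex at $s,s+1$ agrees with the geometric Hecke operator only away from the diagrams with a cup at $s$. On these diagrams closed loops appear, and with them the dependence on $N$. Most of the work consists of separating the loops from the rest.

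Several ingredients come from earlier work. The graph calculus is due to Kauffman and Vogel \cite{KV}. The potential $xy^2+x^{N-1}$ for $\mathfrak{so}_N$ goes back to Gukov and Walcher \cite{GW}. Khovanov and Rozansky \cite{KR} used it to build the four-valent vertex from two smoothings and a virtual crossing. We trade $y$ for the Clifford generator $\theta$, in the spirit of \cite{BEH}, and Lemma~\ref{lem:X} is the counterpart of their construction. The ring $A$ with its odd power sums also occurs for the queer Lie superalgebra, \cite{PS}. Odd symmetric polynomials are taken from \cite{EKL}, and our Hom formula follows Soergel's method \cite{Soergel}.

Fishel and Grojnowski \cite{FG} defined a canonical basis of $\BMW_n$ in order to study cells. For fixed $N$ there are also Lusztig's bases of tensor invariants \cite{Lusztig} and Webster's categorified tensor products \cite{Webster}. We expect that $(C_\mu)$ specializes to the dual canonical basis of invariants in type $\mathrm D$, but we do not prove this. Centralizers of spin representations in type $\mathrm B$ are treated, by folding, in \cite{BER}. We work in characteristic zero and give no explicit bound for $N$.

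\section{Basics}
\renewcommand{\thetheorem}{\arabic{section}.\arabic{theorem}}

\subsection{Diagrammatics}
Mark the points $1,\dots,2n$ counterclockwise on the boundary of a disc. Let $\mB_n$ be the set of \emph{Brauer diagrams}, that is of partitions of these points into pairs, called arcs. Let $\ell(\la)$ be the number of crossing pairs of arcs. For $1\le s<2n$ let $\mB_n^s$ be the set of diagrams with a \emph{cup at $s$}, meaning the arc $\{s,s+1\}$. Inserting such a cup gives a bijection $\mB_{n-1}\to\mB_n^s$, $\la\mapsto\la\cup s$. For $\la\notin\mB_n^s$, exchanging $s$ and $s+1$ gives a diagram $s\la$ with $\ell(s\la)=\ell(\la)\pm1$.

A \emph{graph} is a generic immersion in the disc of some circles and of $n$ intervals ending at the marked points. Its double points are the \emph{vertices}. We fix graphs $\Gamma_\mu$ with $\ell(\mu)$ vertices recursively. If $\mu=\la\cup s$, we insert a cup in $\Gamma_\la$. If $\mu$ has no cup, the left end $s$ of a shortest arc satisfies $\ell(s\mu)<\ell(\mu)$, and we add to $\Gamma_{s\mu}$ a vertex at the ends $s,s+1$.

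The \emph{wheel} $W_m$ is an $m$-gon whose $j$-th vertex is joined to the ends $2j-1$ and $2j$. So $W_0$ is a circle. A \emph{flip} replaces a subgraph $W_3$ by its rotation through one step. We use the following classical result, which goes back to Steinitz, see \cite{CGV}, \cite{CIM}.

\begin{prop}\label{steinitz}
Every graph can be transformed by flips either into some $\Gamma_\mu$ or into a graph containing $W_0$, $W_1$ or $W_2$.
\end{prop}

Let $O_m$ consist of cups at $1,3,\dots,2m-1$. For $j=1,2,3$ let $D_j$ be the graph with six ends which has a cup at $2j-1$ and one vertex joined to the other four ends.

\subsection{BMW algebras}
The module $\BMW_n$ is spanned over $\mQ(q)[a^{\pm1}]$ by framed unoriented tangles with $2n$ ends, modulo the local relations
\[
g-g^{-1}=(q-q^{-1})(1-e),\qquad ge=a^{-1}e,\qquad W_0=1+[a;0].
\]
Here $g$ is a crossing and $1,e$ are its smoothings. The module is free of rank $(2n-1)!!$, \cite{Morton}. The product is juxtaposition followed by $n$ nested caps.

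The element $b=q+q^{-1}e-g$ is invariant under rotation and under the bar involution. Reading each vertex as $b$, we view graphs as bar invariant elements, and they span $\BMW_n$. By \cite{KV} they satisfy the local relations
\begin{gather}\label{KV}
\begin{gathered}
W_0=1+[a;0],\qquad W_1=(q+q^{-1}+[a;1])O_1,\\
W_2=(q+q^{-1})b+(1+[a;2])O_2,\\
W_3-D_1-D_2-D_3-[a;3]O_3\ \text{ is invariant under rotation.}
\end{gathered}
\end{gather}
By Proposition~\ref{steinitz} and a comparison of ranks, these are defining relations and the $\Gamma_\mu$ form a basis. We write $b_s$, $e_s$, $g_s$ for the operators attaching $b$, $e$, $g$ at the ends $s,s+1$.

\section{Orbits in the flag variety}\label{sec:geometry}
Cohomology is taken with rational coefficients. For a graded space $M$ we denote by $q^mM$ its shift up by $m$ and by $h(M)$ its Hilbert series.

\subsection{Orbits and oriented diagrams}
Let $\Fl$ be the variety of complete flags $\cF$ in $V\oplus V^*$. The diagonal torus $T$ of $\mathrm{GL}(V)\subset H$ has weights $t_1,\dots,t_n$ on $V$. A $T$-fixed flag is an ordering of the weights $\pm t_i$. Joining the position of $t_i$, a \emph{source}, to the position of $-t_i$, a \emph{target}, gives an \emph{oriented diagram}. We identify $\mB_n$ with the oriented diagrams in which every source precedes its target.

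\begin{lemma}\label{lem:orbits}
The $H$-orbits in $\Fl$ are indexed by oriented diagrams. The stabilizers are connected solvable groups of rank $n$. Moreover, with $\le$ the closure order:
\begin{enumerate}
\item The orbit $\la\in\mB_n$ has codimension $\ell(\omega)-\ell(\la)$. We extend $\ell$ to all orbits by this formula.
\item If $s\la$ is obtained from $\la$ by exchanging the positions $s$ and $s+1$, then $\ell(s\la)=\ell(\la)\pm1$. A fibre of the projection forgetting $\cF_s$ which meets $\la$ consists of a point in the smaller and an affine line in the larger of these two orbits.
\item Only the open orbit $\omega$ satisfies $s\la<\la$ for all $s$. Only one orbit $\la_0$ satisfies $s\la>\la$ for all $s$, and it is the unique closed orbit.
\item Two diagrams which differ by exchanging two sources are comparable. So are two diagrams which differ by exchanging a source and a target, and here the larger one has the source on the left.
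\item The union $\Omega$ of the orbits in $\mB_n$ is open. The union $\Omega^s$ of the orbits in $\mB_n^s$ is closed in $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
The orbits of the parabolic subgroup stabilizing $V^*$ are indexed by the set of sources. Each is a bundle over $\Fl(V)\times\Fl(V^*)$ whose fibres are orbits of the unipotent radical $\Hom(V,V^*)$. The Bruhat decomposition for $\mathrm{GL}(V)$ now gives the classification, the stabilizers and the first part of (4).

It also gives the weights of the normal space to an orbit. There is a weight $t_i+t_j$ whenever the target of $i$ precedes the source of $j$. There is a weight $t_j-t_i$ whenever the source of $i$ precedes that of $j$ and the target of $j$ precedes that of $i$. Counting these gives (1), (3) and the first part of (2). Every orbit meeting a $T$-stable fibre meets it in a $T$-fixed point, since stabilizers have full rank. This gives the rest of (2). For the second part of (4) use a root subgroup of $\Hom(V,V^*)$.

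Finally, view $l\in V^*$ also as a linear form on $V\oplus V^*$. The dimension of
\[
\{l\in\cF_j\cap V^*\mid l(\cF_i)=0\}
\]
is $H$-invariant and upper semicontinuous. It counts the arcs with target $\le j$ and source $>i$. The cases $i=j$ and $(i,j)=(s-1,s+1)$ give (5).
\end{proof}

\subsection{Lattices and the Hom formula}
Let $R=\mQ[x_1,\dots,x_{2n}]$ with $x_i=c_1(\cF_i/\cF_{i-1})$ of degree $2$. Let $S=H_H^*(\mathrm{pt})$ be the ring of symmetric polynomials in the $t_i$. The ring $\tR=H^*_H(\Fl)$ is a quotient of $R\otimes S$. The equivariant cohomology of the orbit $\la$ is its quotient $R_\la=\mQ[t_1,\dots,t_n]$, in which $x_i$ is the weight at position $i$. We call $\operatorname{Spec}R_\la$ the \emph{plane} $\la$.

A \emph{lattice} is a graded $\tR$-module $\cN$ which is free of finite rank over $S$. It embeds in the sum of its fibres $\cN_\la$ at the generic points of the planes. Choose a total order refining $\le$. Let $\cN_{[\la]}\subset\cN_\la$ be the image of the elements supported on $\la$ and earlier planes. We call $\cN$ \emph{filtered} if, for some such order, each $\cN_{[\la]}$ is a free $R_\la$-module. If its graded rank is $r_\la$, we put
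\[
\ch\cN=\sum_\la q^{\ell(\la)}r_\la\Delta_\la ,
\]
where the $\Delta_\la$ are formal symbols, orthonormal for a bilinear form $(\ ,\ )$. We write $B_s=R\otimes_{R^s}-$. We define a self-adjoint operator $\mathsf b_s$ by
\[
\mathsf b_s\Delta_\la=\Delta_{s\la}+q\Delta_\la,\qquad \mathsf b_s\Delta_{s\la}=\Delta_\la+q^{-1}\Delta_{s\la}\qquad(\la<s\la).
\]

Let $\IC_\mu$ be the intersection complex of the closure of $\mu$, placed so that it sits in degree $0$ on $\mu$. Put
\[
p_{\la,\mu}=\sum_i\dim\mathcal H^i(\IC_\mu)_\la\;q^{\ell(\mu)-\ell(\la)-i}\ \in\ \delta_{\la,\mu}+q\mZ_{\ge0}[q],\qquad \tI_\mu=H^*_H(\Fl,\IC_\mu).
\]
By Lemma~\ref{lem:orbits}(2),(3) the usual arguments for Schubert varieties apply, see \cite{MS}, \cite{JMW}. Pushing forward and pulling back along the projection forgetting $\cF_s$ preserves the vanishing of odd stalks and costalks, and induces $B_s$ on cohomology. By the decomposition theorem \cite{BBD} it preserves semisimplicity. Starting from $\la_0$, it produces every $\IC_\mu$ as a summand. Hence $\tI_\mu$ is a lattice, filtered for every order by the costalks, with
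\[
\ch\tI_\mu=q^{\ell(\mu)}\sum_\la p_{\la,\mu}\Delta_\la .
\]
Moreover $B_s\tI_\nu$ is the cohomology of a direct sum of even shifts of the $\IC_\la$, which is Verdier self-dual up to shift.

For $\mu\in\mB_n$ put $\cI_\mu=H^*_H(\Omega,\IC_\mu)$. It is the image of $\tI_\mu$ in the sum of the fibres at $\la\in\mB_n$. In particular $\cR=\cI_\omega=H_H^*(\Omega)$ is the image of $R\otimes S$ in $\prod_{\la\in\mB_n}R_\la$. The following is proved in Section~\ref{app:hom}.

\begin{prop}[Hom formula]\label{prop:hom}
We have $\ch B_s\tI_\mu=q\,\mathsf b_s\ch\tI_\mu$. If $\cN$ is a filtered lattice supported on $\mB_n$, then
\[
h\big(\Hom_{\tR}(\tI_\mu,\cN)\big)=q^{-\ell(\mu)}(1-q^2)^{-n}\Big(\sum_\la p_{\la,\mu}\Delta_\la,\ \ch\cN\Big).
\]
\end{prop}

\begin{corollary}\label{cor:hom}
Let $\mu,\nu\in\mB_n$.
\begin{enumerate}
\item The space $\Hom(q^{-\ell(\mu)}\cI_\mu,q^{-\ell(\nu)}\cI_\nu)$ has Hilbert series in $\delta_{\mu,\nu}+q\mZ[[q]]$.
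\item We have $\Hom(\cI_\mu,\cR)\cong q^{2\ell(\omega)-2\ell(\mu)}\cI_\mu$.
\end{enumerate}
\end{corollary}

\begin{proof}
Maps from $\tI_\mu$ to a lattice supported on $\mB_n$ factor through $\cI_\mu$. So the series in (1) is $(1-q^2)^{-n}\sum_{\la\in\mB_n}p_{\la,\mu}p_{\la,\nu}$. In (2), Verdier duality gives a map from right to left. It is injective, since Poincar\'e duality on $\Fl$ shows that the pairing is non-degenerate on every generic fibre. The Hilbert series agree by Proposition~\ref{prop:hom}.
\end{proof}

\subsection{Cups}
For fixed $s$ we denote by $\cN_\cup\subset\cN$ the submodule supported on the planes in $\mB_n^s$.

\begin{prop}\label{prop:cups}
We have $\cI_{\la\cup s}\cong\mQ[x_s]\otimes\cI_\la$ for $\la\in\mB_{n-1}$. For any $\mu\in\mB_n$, the lattice $(\cI_\mu)_\cup$ is a direct sum of even shifts of these.
\end{prop}

\begin{proof}
Let $\gamma$ be the cocharacter of $T$ dual to $t_1$. Let $\Phi$ be the component of its fixed locus with $t_1,-t_1$ at the positions $s,s+1$. This is the flag variety for $n-1$, and $\Phi\cap\Omega$ is the corresponding open set $\Omega'$. Let $l\subset V^*$ be the line of weight $-t_1$. Its stabilizer in $H$ is $(\mC^*\times H')\ltimes U$, where $H'$ is the group for $n-1$ and $U$ is the subgroup with negative $\gamma$-weights. Let $\Phi^-\to\Omega'$ be the Bia{\l}ynicki-Birula bundle with negative weights.

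Along an orbit in $\mB_n^s$, the normal weights listed in the proof of Lemma~\ref{lem:orbits} are all non-negative on $\gamma$, because a cup encloses no other arc. Hence $U$ has an open orbit on each fibre of $\Phi^-\to\Omega'$. Being unipotent, it is transitive on the fibre.

The proof of Lemma~\ref{lem:orbits}(5) attaches to each flag in $\Omega^s$ a unique line in $V^*$. The fibre of $\Omega^s\to\mathbb P(V^*)$ over $l$ is $U\cdot\Omega'=\Phi^-$, because every orbit in $\Omega^s$ meets $\Omega'$. Thus restriction identifies $H$-equivariant complexes on $\Omega^s$ with $(\mC^*\times H')$-equivariant complexes on $\Omega'$. It takes $\IC_{\la\cup s}$ to $\IC_\la$. The first claim follows.

As $\IC_\mu$ is constant along the fibres of $\Phi^-$, its restriction to $\Omega'$ is a shift of its hyperbolic restriction. By Braden's theorem \cite{Braden}, the latter is a direct sum of shifted simple perverse sheaves. The shifts are even, and the decomposition holds equivariantly since odd extension groups vanish. By duality the $!$-restriction of $\IC_\mu$ to $\Omega^s$ is also such a sum. Its cohomology is $(\cI_\mu)_\cup$.
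\end{proof}

\section{Skew polynomial rings and Soergel modules}

\subsection{Modules}
For a finite set of \emph{legs} let $A$ be the $\mQ$-algebra generated by elements $\theta_i$ of degree $1$, one for each leg, with $\theta_i\theta_j=-\theta_j\theta_i$ for $i\ne j$. The $x_i=\theta_i^2$ generate a central polynomial ring $R$. A \emph{module} is a finitely generated graded $A$-module killed by all odd power sums of the $x_i$. Tensor products, for disjoint sets of legs, follow the Koszul sign rule, parity being the degree modulo $2$. For two legs we put
\[
\alpha_{ij}=A/A(\theta_i+\theta_j),\qquad \alpha^-_{ij}=A/A(\theta_i-\theta_j).
\]
Both are free of rank one over $\mQ[\theta_i]$ and over $\mQ[\theta_j]$.

Let the legs be $1,\dots,2n$. Then a module $M$ is supported on the planes $\la\in\mB_n$, viewed in $\operatorname{Spec}R$. We write $M_\la$ for its localization at the generic point of $\la$, and define $M_\cup$ as for lattices. Over the function field of a plane, $A$ becomes a split Clifford algebra. It has two simple supermodules, of dimension $2^n$, which differ by parity.

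We call $M$ \emph{small} if $\dim M\le n-2$. We call it \emph{reflexive} if its associated primes are planes and it satisfies Serre's condition $S_2$. We put $M^\vee=\Ext_R^n(M,R)$, with each $\theta_i$ acting by its transpose, shifted so that $\alpha^{\otimes n}$ is self-dual. This is a duality on Cohen--Macaulay modules of dimension $n$, and it commutes with tensor products.

\subsection{Flat vectors}
Define elements $\ve_j\in A$ by
\[
\ve(w)=\sum_j\ve_jw^j=(1+w\theta_1)\cdots(1+w\theta_{2n}).
\]
They generate the ring $\Lambda$ of odd symmetric polynomials. We need the following facts from \cite[Section 2]{EKL}. We have $h(\Lambda)=\prod_{j=1}^{2n}(1-q^j)^{-1}$, and $A$ is free over $\Lambda$ on either side. If $i+j$ is even then $\ve_i$ and $\ve_j$ commute, and if $i+j$ is odd then
\begin{equation}\label{EKL}
\ve_i\ve_j+(-1)^i\ve_j\ve_i=(-1)^i\ve_{i+1}\ve_{j-1}+\ve_{j-1}\ve_{i+1}.
\end{equation}

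\begin{definition}
A vector is \emph{flat} if it is killed by $\ve_1,\ve_3,\dots$. Let $Y=Y_n$ be the quotient of $A$ by the left ideal generated by these elements, and $v$ its generator. Let $\mV(M)=\Hom_A(Y,M)^{\mathrm{ev}}$ be the space of flat vectors of even degree in $M$.
\end{definition}

By \eqref{EKL} and induction on $i$, the left ideal of $\Lambda$ generated by $\ve_1,\ve_3,\dots$ is two-sided. So the $\ve_{2j}$ act on flat vectors. We record three ways of producing such vectors.

First, the odd part of $(1+w\theta_1)\ve'(w)$ is $w\theta_1\ve'_{\mathrm{ev}}(w)+\ve'_{\mathrm{odd}}(w)$. It is unchanged if the first factor is moved to the end. Hence flatness depends only on the cyclic order of the legs.

Second, tensor products of flat vectors are flat. The generator of $\alpha_{s,s+1}$ is flat, and inserting it multiplies the action of $\ve(w)$ by $1-w^2x_s$.

Third, let $s$ be the automorphism exchanging $\theta_s$ and $-\theta_{s+1}$, let $M^s$ be the twist of $M$, and put $\sigma_s=\theta_s+\theta_{s+1}$. Then $\ve(w)\sigma_s=\sigma_s\,s(\ve(-w))$. So for flat $f\in M$ the vector
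\begin{equation}\label{swap}
\sigma_sf\in M^s
\end{equation}
is flat, with the same action of $\ve(w)$. Note that $\sigma_s^2=x_s+x_{s+1}$.

\begin{lemma}\label{lem:Y}
The module $Y$ is Cohen--Macaulay with $h(Y)=(1-q)^{-2n}\prod_{j=1}^n(1-q^{2j-1})$. For each $\la\in\mB_n$ the fibre $Y_\la$ is simple, and $\ve(w)v=\prod_i(1-w^2t_i)v$ in it. Moreover $Y^\vee\cong q^{-2\ell(\omega)}Y$.
\end{lemma}

\begin{proof}
Following the construction of $\Gamma_\la$, with \eqref{swap} at the vertices, we find for each $\la$ a flat vector which is non-zero at the generic point of $\la$ and on which $\ve(w)$ acts as stated. In particular $\Lambda/(\ve_1,\ve_3,\dots)=S$. So $Y=A\otimes_\Lambda S$ is free over $S$, which gives the first claim.

Multiplying $\ve(w)$ by the reversed product of the $1-w\theta_i$ and applying the result to $v$ gives $\prod(1-w^2x_i)=\prod(1-w^4t_i^2)$ on $Y$. So the odd power sums kill $Y$. Every plane occurs in $Y$, and by the Hilbert series it occurs with length one.

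As $A$ is a Frobenius algebra over $R$, the dual $Y^\vee$ is a shift of $\Ext^n_A(Y,A)=\Ext^n_\Lambda(S,\Lambda)\otimes_\Lambda A$, made into a left module by reversing products. Reversal changes each $\ve_j$ by a sign. So $Y^\vee=A\otimes_\Lambda S'$, where $S'$ has the Hilbert series of $q^{-2\ell(\omega)}S$. For parity reasons $S'$ is an $S$-module. Its lowest vector generates a free $S$-module, since every non-zero submodule of $Y^\vee$ has dimension $n$. Hence $S'\cong q^{-2\ell(\omega)}S$.
\end{proof}

It follows that $\mV(M)$ is an $\cR$-module. It also follows that a map out of $Y$ is injective once it is non-zero on each plane.

\subsection{The vertex}
For four legs we put
\[
X=Y_2,\quad I=\alpha_{12}\otimes\alpha_{34},\quad E=\alpha_{23}\otimes\alpha_{14},\quad P=\alpha_{13}^-\otimes\alpha_{24}^-,\quad \beta=x_1+x_3 .
\]
The flat generators give surjections $\pi_I\colon X\to I$ and $\pi_E\colon X\to E$. Since $P$ is the twist of $I$ for $s=2$, formula \eqref{swap} gives $\pi_P\colon X\to q^{-1}P$. These three maps are jointly injective.

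\begin{lemma}\label{lem:X}
The module $X$ has a filtration with subquotients $q^2E$, $qP$, $I$ from bottom to top, and one with subquotients $q^2I$, $qP$, $E$. The inclusions $\iota_E$, $\iota_I$ satisfy
\[
\iota_E\pi_E+\iota_I\pi_I=\beta,\qquad \pi_E\iota_E=\beta,\qquad\pi_I\iota_I=\beta .
\]
In particular $X$ is free over each $\mQ[\theta_i]$.
\end{lemma}

\begin{proof}
Eliminating $\theta_4$ and expanding shows that modulo $A\ve_1$
\[
\ve_3\equiv(\theta_2+\theta_3)(\theta_1-\theta_3)(\theta_1+\theta_2)=(\theta_1+\theta_2)(\theta_1-\theta_3)(\theta_2+\theta_3).
\]
If $y,z$ anticommute and $(y+z)m=0$, then $(y-z)ym=0$. So $v_1=(\theta_1+\theta_2)v$ is killed by $\theta_1+\theta_2-\theta_3-\theta_4$, and
\begin{equation}\label{iota}
v_2=(\theta_1-\theta_3)v_1=\big(x_1-(\theta_2+\theta_3)\theta_1-\theta_3\theta_2\big)v
\end{equation}
is killed by $\theta_1-\theta_2-\theta_3+\theta_4$. It is also killed by $\theta_2+\theta_3$. Thus $Av_2$, $Av_1/Av_2$ and $X/Av_1$ are quotients of $q^2E$, $qP$ and $I$. They are equal to them by the Hilbert series. The second filtration is obtained in the same way from $v_2'=-(\theta_1-\theta_3)(\theta_2+\theta_3)v$. Finally $v_2+v_2'=\beta v$ and $\pi_I\iota_E=0=\pi_E\iota_I$.
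\end{proof}

\subsection{Soergel modules}
Call a module $M$ \emph{admissible} if it is reflexive and $M/A\mV(M)$ is small.

\begin{prop}\label{prop:V}
The functor $\mV$ is an equivalence from admissible modules to reflexive $\cR$-modules concentrated in even degrees. Let $M$ be admissible. Then $M_\cup$ is admissible, and any reflexive submodule $\cN\subset\mV(M)$ with $M/A\cN$ small equals $\mV(M)$.
\end{prop}

\begin{proof}
Let $\pp$ be a prime of height one of $\cR$. We claim that $Y_\pp$ is free over $\cR_\pp$, and that $\Hom(Y_\pp,Y_\pp\otimes\cN)^{\mathrm{ev}}=\cN$ for every finitely generated torsion free $\cR_\pp$-module $\cN$. If $\pp$ lies on only one plane, then $\cR_\pp$ is a discrete valuation ring and the claim follows from Lemma~\ref{lem:Y}.

Otherwise four legs take the values $\tau,\tau,-\tau,-\tau$ at $\pp$, with $\tau\ne0$, and the other arcs take generic values. Exactly two planes pass through $\pp$. The four signs do not alternate, since $S$ would then separate the two planes. The ring $\cR_\pp$ is a node, and $A\otimes_R\cR_\pp$ is the Clifford algebra of a non-degenerate form. After strict henselization it is a matrix superalgebra. Then $Y_\pp$ corresponds to a torsion free module over the node with rank one on each branch. Such a module is either free of rank one or the direct sum of its two branches. So it remains to exclude a splitting.

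Start with the flat generator of $X\otimes\alpha^{\otimes(n-2)}$ and shuffle the legs into their positions by \eqref{swap}. We never have to exchange two of the four special legs, nor the two ends of an arc. So all the $\sigma_s$ used are invertible at our point. Hence $Y_\pp$ maps onto, and thus isomorphically onto, a twist of the localization of $X\otimes\alpha^{\otimes(n-2)}$. Here $X$ is localized at a point where $\beta=0$, lying on the plane of $I$ or of $E$. By Lemma~\ref{lem:X}, the submodule of $X$ supported on this plane maps to the corresponding quotient by multiplication with $\beta$. So there is no splitting, and the claim is proved.

Reflexive modules and their homomorphisms are determined in codimension one. For admissible $M$ the map $Y\otimes_\cR\mV(M)\to M$ is generically injective. In codimension one it is surjective with torsion free source, hence bijective. So the reflexive hull of $Y\otimes_\cR-$ is inverse to $\mV$. The last two statements follow since $Y_\pp$ is faithfully flat.
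\end{proof}

\begin{definition}
Let $M_\mu$ be the admissible module with $\mV(M_\mu)=\cI_\mu$. A \emph{Soergel module} is a finite direct sum of even shifts of the $M_\mu$.
\end{definition}

By Corollary~\ref{cor:hom} the only degree zero endomorphisms of $M_\mu$ are scalars. Propositions~\ref{prop:cups} and~\ref{prop:V} give
\begin{equation}\label{cuppart}
M_{\la\cup s}\cong\alpha\otimes M_\la,\qquad (M_\mu)_\cup\cong\alpha\otimes M'\ \text{ for a Soergel module }M'.
\end{equation}

\section{Caps and wall crossing}

\subsection{Gluing two legs}
Let $M$ be a module and $i,j$ two of its legs. Put $\sigma=\theta_i+\theta_j$ and $u=x_i$, and let $A'$ be the algebra of the other legs. We define $A'[u]$-modules
\[
K(M)=\ker\sigma,\qquad T(M)=M/\sigma M,\qquad L(M)=T(M)/Z(M).
\]
Here $Z(M)\subset T(M)$ is the largest \emph{$u$-finite} submodule, that is the largest one which is finitely generated over $A'$. On $\alpha_{ij}$ we have $\sigma\theta_i^kv=(1-(-1)^k)\theta_i^{k+1}v$. Therefore
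\begin{equation}\label{circle}
K(\alpha)=\mQ[u],\qquad Z(\alpha)=\mQ,\qquad L(\alpha)=q\mQ[u].
\end{equation}
If $M=M_1\otimes M_2$, where $i$ belongs to $M_1$ and $M_2$ is free over $\mQ[\theta_j]$, then $K(M)=0$. For $M_2=\alpha$ we get $T(M)=M_1$.

\begin{lemma}\label{lem:flat}
Let $i,j$ be adjacent and $f\in M$ flat. Then $f$ is flat in $T(M)$, and $\theta_if$ is flat in $T(M)/A'[u]f$.
\end{lemma}

\begin{proof}
We may assume that $i,j$ are the first two legs. Then $\ve_{\mathrm{odd}}=(1+w^2\theta_i\theta_j)\ve'_{\mathrm{odd}}+w\sigma\ve'_{\mathrm{ev}}$. Modulo $\sigma A$ this gives
\[
\ve_{\mathrm{odd}}\equiv(1+w^2u)\ve'_{\mathrm{odd}},\qquad \theta_i\ve_{\mathrm{odd}}\equiv-(1-w^2u)\ve'_{\mathrm{odd}}\theta_i+2wu\,\ve'_{\mathrm{ev}} .
\]
Apply both to $f$, and invert $1\pm w^2u$ as a power series in $w$.
\end{proof}

\subsection{Attaching a vertex}
Fix $s$ and a module $M$ with legs $1,\dots,2n$. From now on $K(M)$, $T(M)$, $Z(M)$, $L(M)$ refer to the legs $s,s+1$. Let $Q$ be a subquotient of one of the filtrations of $X$, with its legs renamed $i,s,s+1,j$. Gluing $j$ to the old leg $s+1$ of $M$ gives a module $Q*M$, which is exact in $Q$ and in $M$. We then apply $K,T,Z,L$ to $i$ and the old leg $s$. Thus $T(X*M)$ is $M$ with a vertex attached, and $\beta=u+x_{s+1}$. Put $\overline X=X/\iota_E(q^2E)$.

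\begin{lemma}\label{lem:vertex}
We have $K(X*M)\cong q^2\alpha\otimes K(M)$ and $L(X*M)\cong\alpha\otimes L(M)$. There are exact sequences, natural in $M$,
\begin{gather}
0\to q^2\alpha\otimes Z(M)\to Z(X*M)\to T(\overline X*M)\to(\alpha\otimes L(M))/\beta\to0,\label{four}\\
0\to qM^s\to T(\overline X*M)\to M\to0.\label{three}
\end{gather}
For $\la\notin\mB_n^s$ the maps $\pi_I,\pi_P$ give an isomorphism
\begin{equation}\label{generic}
T(X*M)_\la\cong M_\la\oplus(q^{-1}M^s)_\la,\qquad v\otimes f\mapsto(f,\sigma_sf).
\end{equation}
\end{lemma}

\begin{proof}
We have $K(I*M)=K(P*M)=0$, $T(I*M)=M$ and $T(P*M)=M^s$. Moreover $K(E*M)=\alpha\otimes K(M)$ and $T(E*M)=\alpha\otimes T(M)$, up to the sign of $u$. The first filtration of $X$ and the snake lemma give the formula for $K$, the sequence \eqref{three}, and
\[
0\to q^2\alpha\otimes T(M)\to T(X*M)\to T(\overline X*M)\to0 .
\]
By the second filtration, $\pi_E\colon T(X*M)\to\alpha\otimes T(M)$ is surjective with $u$-finite kernel. This gives the formula for $L$. Since $\pi_E\iota_E=\beta$, the displayed sequence maps onto
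\[
0\to q^2\alpha\otimes L(M)\xrightarrow{\ \beta\ }\alpha\otimes L(M)\to(\alpha\otimes L(M))/\beta\to0,
\]
and taking kernels gives \eqref{four}. Finally $X\to I\oplus q^{-1}P$ is an isomorphism wherever $x_s\ne\pm x_{s+1}$.
\end{proof}

The functor $D\mapsto(\alpha\otimes D)/\beta$ is exact and preserves dimensions, since $\alpha$ is free of rank two over $\mQ[x_{s+1}]$.

Put $X$ at each vertex of the wheel $W_m$, $1\le m\le3$, and glue all inner edges but one. This gives the modules $X*\alpha$, $X*X$ and $X*(X*X)$. We write $K_m,Z_m,L_m$ for the result of applying $K,Z,L$ to the last edge, and use \eqref{circle} for $m=0$. We also write $O_m$ and $D_j$ for the corresponding tensor products of copies of $\alpha$ and $X$. The next lemma, proved in Section~\ref{app:wheels}, lifts \eqref{KV}.

\begin{lemma}\label{lem:wheels}
We have $K_m\cong q^{2m}O_m[u]$ and $L_m\cong qO_m[u]$, and
\[
Z_1\cong\alpha\oplus q^2\alpha,\qquad Z_2\cong X\oplus q^2X\oplus q^2O_2,\qquad Z_3\cong Y_3\oplus q^2(D_1\oplus D_2\oplus D_3).
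\]
In $Z_1$, the map $\pi_I$ is bijective on the first summand, and the second summand is the image of $\iota_E$.
\end{lemma}

\subsection{Comparison with the Hecke operator}
We call $M_\nu$ \emph{self-dual} if it is Cohen--Macaulay and $M_\nu^\vee\cong q^{-2\ell(\nu)}M_\nu$. Assume that $M=M_\nu$ and all $M_\la$, $\la\in\mB_{n-1}$, are self-dual. Let $M'$ be as in \eqref{cuppart}, and put $M''=q^{2\ell(\nu)}M'^\vee$. Then $M''$ is a Soergel module, and $K(M)=K(M_\cup)=M'[u]$. Consider the condition
\begin{equation}\label{good}
L(M)\cong qM''[u]\quad\text{and}\quad Z(M)\text{ is a Soergel module.}
\end{equation}

\begin{prop}\label{prop:step}
Assume \eqref{good}. Then $Z=Z(X*M)$ is a Cohen--Macaulay Soergel module with $Z^\vee\cong q^{-2\ell(\nu)-2}Z$. For $\la\in\mB_n\setminus\mB_n^s$, the graded multiplicity of $M_\la$ in $Z$ equals that of $\tI_\la$ in $B_s\tI_\nu$.
\end{prop}

\begin{proof}
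\emph{Step 1: duality.} The other three terms in \eqref{four} are Cohen--Macaulay of dimension $n$ or zero. Hence $Z$ is Cohen--Macaulay of dimension $n$.

The module $M_1=X*M$ is the cokernel of an injective endomorphism $\sigma$ of $X\otimes M$. So it is Cohen--Macaulay of dimension $n+1$, and self-dual up to shift. Dualize
\[
0\to K(M_1)\to M_1\to M_1\to T(M_1)\to0
\]
over $R[u]$, using that $L(M_1)$ is Cohen--Macaulay of dimension $n+1$. Up to shifts we get an exact sequence $0\to Z^\vee\to T(M_1^\vee)\to K(M_1)^\vee$. The last term has no non-zero $u$-finite submodule. So $Z^\vee$ is a shift of $Z$. The shift is read off from
\[
h(Z)=(1+q+q^2)h(M)+\frac{q^3h(M')-q\,h(M'')}{(1-q)(1-q^2)} .
\]

\emph{Step 2: the cup part.} We claim that $Z_\cup\cong q^2\alpha\otimes Z(M)\oplus M_\cup$, so that $Z_\cup$ is a Soergel module. Apply Lemma~\ref{lem:wheels} to $X*M_\cup=(X*\alpha)\otimes M'$. It gives a section of $\pi_I\colon Z_\cup\to M_\cup$. It also shows that $q(M_\cup)^s$ injects into $(\alpha\otimes L(M_\cup))/\beta$.

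The map $T(M_\cup)\to T(M)$ has $u$-finite kernel, so $L(M_\cup)\subset L(M)$. Hence $q(M_\cup)^s$ also injects into $(\alpha\otimes L(M))/\beta$. By \eqref{four} and \eqref{three}, the kernel of $\pi_I$ on $Z_\cup$ is therefore $q^2\alpha\otimes Z(M)$.

\emph{Step 3: flat vectors.} An odd shift of a Soergel module has no non-zero even flat vector, because its generic fibres have the wrong parity. So by Lemma~\ref{lem:flat}, $\mV(M)$ maps into $\mV(Z(M))$, and $v\otimes\mV(M)$ lies in $\mV(Z)$. Put
\[
\cN=R\,(v\otimes\mV(M))+\mV(Z_\cup)\subset\mV(Z).
\]
By \eqref{generic}, $\cN/\mV(Z_\cup)$ is isomorphic to the image $\cN'$ of $B_s\tI_\nu$ in the fibres at $\la\in\mB_n\setminus\mB_n^s$. In particular $\cN$ is an $\cR$-submodule, and we have an exact sequence
\begin{equation}\label{ext}
0\to\mV(Z_\cup)\to\cN\to\cN'\to0 .
\end{equation}
Use a total order which lists first the orbits outside $\Omega$, then those in $\Omega^s$, and then the rest. We see that all three terms are filtered lattices, and that their characters add up.

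\emph{Step 4: the module $Z/A\cN$ is small.} Let $M_0=A\mV(M)$, so that $M/M_0$ is small. Put $D=T(M_0)/A'\mV(M)$. By Lemma~\ref{lem:flat}, $D$ is generated by odd flat vectors. So at the generic point of a plane in $\mB_{n-1}$ its composition factors have the parity opposite to those of $Z(M)$. Up to small modules, the kernel of $D\to L(M)$ is a quotient of $Z(M)$. Hence this kernel is small.

The map $\pi_E$ induces a surjection $T(\overline X*M_0)\to(\alpha\otimes T(M_0))/\beta$. Its kernel is generated over $A$ by the $\sigma_sv\otimes m$, $m\in M_0$. Write $\theta$ for the variable of the old leg $s$, and $\sigma$ for the sum of the variables of the old legs $s,s+1$. It suffices to take $m=f$, $\theta f$, $\sigma f$, $\sigma\theta f$ with $f\in\mV(M)$. We move these variables to the first tensor factor. Since $\ve_1v=0$, the last two cases reduce to the first two. By \eqref{iota}, we have $\sigma_s\theta_iv=(u-\theta_{s+1}\theta_s)v$ in $\overline X$. So the kernel lies in $A(v\otimes\mV(M))$, and
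\[
T(\overline X*M_0)\big/A(v\otimes\mV(M))\cong(\alpha\otimes D)/\beta .
\]
This module maps to $(\alpha\otimes L(M))/\beta$ with small kernel. By \eqref{three}, replacing $M_0$ by $M$ changes it only by a small module. Now \eqref{four} and Step 2 give the claim. By Proposition~\ref{prop:V}, $Z$ is admissible and $\mV(Z)=\cN$.

\emph{Step 5: splitting.} By Proposition~\ref{prop:hom} and a comparison of Hilbert series, $\Hom(B_s\tI_\nu,-)$ is exact on \eqref{ext}. So the map $B_s\tI_\nu\to\cN'$ lifts to $\cN$. Take the summands $q^m\tI_\la$ of $B_s\tI_\nu$ with $\la\in\mB_n\setminus\mB_n^s$, and let $\cJ$ be the direct sum of the corresponding $q^m\cI_\la$. The lift gives $\varphi\colon\cJ\to\cN$, which is bijective on the fibres outside $\mB_n^s$.

Since $Y$ and $Z$ are self-dual up to shift, a map $Y\to Z$ dualizes to a map $Z\to Y$. Composition then gives a pairing $\cN\times\cN\to\cR$ of degree $2\ell(\omega)-2\ell(\nu)-2$, which is non-degenerate on each generic fibre. By Corollary~\ref{cor:hom}(2) and Verdier duality, $\cJ$ carries a perfect pairing of the same degree. So $\varphi$ has an adjoint $\psi\colon\cN\to\cJ$ of degree zero, and $\psi\varphi$ is bijective on the fibres outside $\mB_n^s$.

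No non-zero summand of $\cJ$ is supported on $\mB^s_n$. By Fitting's lemma $\psi\varphi$ is therefore invertible. Hence $\cN=\cJ\oplus\ker\psi$, and $\ker\psi$ is supported on $\mB_n^s$. So $\ker\psi$ is a direct summand of $\cN_\cup=\mV(Z_\cup)$. By Step 2 it is a sum of even shifts of $\cI_\la$ with $\la\in\mB_n^s$.
\end{proof}

\section{Matrix factorizations and the categorification theorem}

\subsection{Factorizations}
Let $N\ge2$ be even. A \emph{factorization} is a graded $A$-module, not necessarily finitely generated, with an operator $d$ of degree $N-1$ which anticommutes with the $\theta_i$ and satisfies $d^2=\sum_ix_i^{N-1}$. Modules are factorizations with $d=0$.

Let $\cD=\cD^N$ be the coderived category of \cite{Positselski}. It is the quotient of the homotopy category by the smallest triangulated subcategory which is closed under direct sums and contains the total objects of short exact sequences. Short exact sequences give triangles, naturally. The translation functor is $q^{1-N}$.

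\begin{lemma}\label{lem:D}
Let $M,M'$ be modules.
\begin{enumerate}
\item The object $M$ is compact in $\cD$, and each $x_i^{N-1}$ acts on it by zero in $\cD$.
\item There is a constant $c$, independent of $N$, such that for $m<N-c$ the morphisms $q^mM\to M'$ in $\cD$ are precisely the module maps of degree zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a finite graded free resolution $(F_\bullet,d_0)$ of $M$. The central element $\sum x_i^{N-1}$ kills $M$. As in \cite[Theorem 7.1]{Eisenbud} there are therefore maps $d_k\colon F_r\to F_{r+2k-1}$ whose sum has this square. Multiply the sum by $(-1)^{\deg}$, and then shift $F_r$ by $q^{r(1-N)}$. This gives a free factorization $F$ of finite rank.

The kernel of $F\to M$ has a finite filtration with contractible subquotients. So $F\cong M$ in $\cD$. Morphisms out of $F$ can be computed in the homotopy category, which gives compactness. For $m<N-c$ there are, for degree reasons, no non-zero homotopies $q^mF\to M'$ and no non-zero components on $F_r$ with $r>0$. This gives (2).

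Finally, fix a basis of $F$, and let $\partial$ multiply a monomial by its degree in $\theta_i$. Then $[\partial,d]$ is a null-homotopy of $2(N-1)x_i^{N-1}$.
\end{proof}

For a factorization $Q$ and two legs $i,j$ put $y=(x_i^{N-1}+x_j^{N-1})/(x_i+x_j)$. We define a factorization over $A'$ by
\[
\Gl(Q)=Q\oplus Q\xi,\qquad d(m+m'\xi)=dm+\sigma m'+(dm'-y\sigma m)\xi,
\]
where $\deg\xi=2-N$. This functor and the tensor product are exact and commute with direct sums, so they descend to $\cD$. Gluings along disjoint pairs of legs commute.

If $\sigma$ is injective, then $\Gl(Q)\to Q/\sigma Q$ is an isomorphism in $\cD$, because $\sigma m\mapsto m\xi$ contracts its kernel. In particular gluing on $\alpha$ is isomorphic to the identity. For a graph $\Gamma$ we put $X$ at each vertex and $\alpha$ on each component without vertices, and glue along all edges. This gives an object $\langle\Gamma\rangle\in\cD$.

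For a module $M$ the same contraction gives a triangle $q^{2-N}K(M)\to\Gl(M)\to T(M)\to$. By Lemma~\ref{lem:D}, $\Gl(M)$ is a summand of the cone of $u^{N-1}$ on it. This cone is an iterated extension of finitely many modules over $A'$. Hence gluing preserves the thick subcategory generated by modules, and all $\langle\Gamma\rangle$ are compact.

\begin{lemma}\label{lem:split}
Let $M$ be a module, and let $M'$, $M''$ be modules over $A'$. Assume that $K(M)\cong M'[u]$ and that there is an $A'[u]$-linear map $T(M)\to qM''[u]$ with $u$-finite kernel and cokernel. Let $Z^\bullet\in\cD$ be its fibre. Then
\[
\Gl(M)\oplus q^NM''[u]\ \cong\ Z^\bullet\oplus q^{2-N}M'[u].
\]
\end{lemma}

\begin{proof}
Let $C$ be the fibre of $\Gl(M)\to qM''[u]$, formed as a shifted mapping cone. We have triangles
\[
C\to\Gl(M)\xrightarrow{\ f\ }qM''[u]\to,\qquad\quad q^{2-N}M'[u]\to C\to Z^\bullet\xrightarrow{\ f'\ },
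\]
in which all maps commute with $u$. In $\cD$, the source of $f$ is killed by $u^{N-1}$. The source of $f'$ is killed by a monic polynomial in $u$ with central coefficients. Monic polynomials are split injective on the targets. Hence $f=f'=0$, and both sides are isomorphic to $C$.
\end{proof}

\subsection{The decomposition theorem}
For a family of objects of $\cD$, let $\Add$ denote the class of summands of arbitrary direct sums of their even shifts.

\begin{lemma}\label{lem:recognize}
Consider a map of graded $A$-modules killed by the odd power sums, with $2n$ legs. Assume that its kernel $Z$ and its cokernel $D$ are finitely generated, and that $\dim D<n$. If its fibre $Z^\bullet$ lies in $\Add(M_\la\mid\la\in\mB_n)$ for all $N$, then $D=0$ and $Z$ is a Soergel module.
\end{lemma}

\begin{proof}
There is a triangle $q^{2N-2}D\to Z\to Z^\bullet\to q^{N-1}D$. Let $N$ be large. Then the $M_\la$ have only scalar endomorphisms in $\cD$. As $Z^\bullet$ is compact, it is a finite sum of objects $q^mM_\la$ with $m$ even.

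There are no non-zero module maps from $D$ to shifts of $M_\la$. By Lemma~\ref{lem:D}(2), the existence of non-zero morphisms in both directions between $q^mM_\la$ and $Z^\bullet$ therefore bounds $|m|$, independently of $N$. So $Z^\bullet\to q^{N-1}D$ vanishes for large $N$, and $q^{2N-2}D$ is a summand of $Z$. But there are no non-zero morphisms $Z\to q^{2N-2}D$. Hence $D=0$, and $Z\cong\bigoplus q^mM_\la$ in $\cD$. By Lemma~\ref{lem:D}(2) this is an isomorphism of modules.
\end{proof}

\begin{theorem}\label{thm:main}
Every $M_\mu$ is self-dual and satisfies \eqref{good} for all $s$. For all $n$ and $N$,
\[
\Add(M_\mu\mid\mu\in\mB_n)=\Add(\langle\Gamma\rangle\mid\Gamma\text{ a graph with $2n$ ends}).
\]
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:wheels} and~\ref{lem:split} we have, for $0\le m\le3$,
\begin{equation}\label{wheelsD}
\langle W_m\rangle\oplus q^NO_m[u]\cong Z_m\oplus q^{2-N+2m}O_m[u].
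\end{equation}
These isomorphisms can be glued into any graph. The module $Y_3$ is invariant under rotation. So by Proposition~\ref{steinitz} and induction on the number of vertices, the class $\mathcal G_n$ on the right hand side equals $\Add(\langle\Gamma_\mu\rangle\mid\mu\in\mB_n)$. This settles $n=0$, and we argue by induction on $n$.

We first show that \eqref{good} holds if $M=M_\nu$ is self-dual and lies in $\mathcal G_n$. Dualizing $M_\cup\subset M$ gives a map $M\to\alpha\otimes M''$. Its kernel and cokernel are supported on planes outside $\mB_n^s$, so they are $u$-finite. The cokernel is small, because all associated primes of $M/M_\cup$ are planes. By \eqref{circle} we get a map $T(M)\to qM''[u]$ with kernel $Z(M)$ and with small $u$-finite cokernel. Since $\Gl(M)\in\mathcal G_{n-1}$, its fibre lies in $\mathcal G_{n-1}$ by Lemma~\ref{lem:split}. Lemma~\ref{lem:recognize} for $n-1$ now gives \eqref{good}.

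In this situation Proposition~\ref{prop:step} applies. Lemmas~\ref{lem:vertex} and~\ref{lem:split} give
\begin{gather}
\Gl(M)\oplus q^NM''[u]\cong Z(M)\oplus q^{2-N}M'[u],\label{capD}\\
\Gl(X*M)\oplus q^N\alpha\otimes M''[u]\cong Z(X*M)\oplus q^{4-N}\alpha\otimes M'[u].\label{vertexD}
\end{gather}

Next we show by induction on $\ell(\mu)$ that $M_\mu$ is self-dual and lies in $\mathcal G_n$. If $\mu$ has a cup, this follows from \eqref{cuppart}. Otherwise $\mu=s\nu$ with $\ell(\nu)<\ell(\mu)$. By Proposition~\ref{prop:step}, $M_\mu$ is the unique indecomposable summand of $Z(X*M_\nu)$ with $\mu$ in its support. So it is self-dual, and it lies in $\mathcal G_n$ by \eqref{vertexD}.

Conversely, \eqref{cuppart} and \eqref{vertexD} show that every $\langle\Gamma_\mu\rangle$ lies in $\Add(M_\la\mid\la\in\mB_n)$.
\end{proof}

\subsection{The Grothendieck ring}
Write $q^{-\ell(\nu)}M'=\bigoplus_{(c,\la)}q^{c-\ell(\la)}M_\la$ for the module attached to $M_\nu$ and $s$ in \eqref{cuppart}. Each summand gives a non-zero map from a shift of $M_{\la\cup s}$ to $M_\nu$. Hence $c\ge0$ by Corollary~\ref{cor:hom}(1).

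\begin{theorem}[Categorification Theorem]\label{thm:cat}
Fix $n$ and let $N$ be large. Every object of $\cS_n^N$ is uniquely a finite direct sum of shifts of the $M_\mu$. The assignment $\Gamma\mapsto q^{-\#\text{vertices}}[\langle\Gamma\rangle]$ defines an isomorphism of algebras
\[
\BMW_n|_{a=q^{N-1}}\ \cong\ \mQ(q)\otimes_{\mZ[q^{\pm1}]}K_0(\cS^N_n).
\]
The classes $C_\mu=q^{-\ell(\mu)}[M_\mu]$ satisfy
\begin{align}
\operatorname{cap}_sC_\nu&=q^{-\ell(\nu)}[Z(M_\nu)]+\sum_{(c,\la)}[a;c]\,C_\la,\label{capK}\\
b_sC_\nu&=q^{-\ell(\nu)-1}[Z(X*M_\nu)]+\sum_{(c,\la)}[a;c+1]\,C_{\la\cup s}.\label{vertexK}
\end{align}
\end{theorem}

\begin{proof}
Gluing $n$ legs is associative, and gluing with $\alpha^{\otimes n}$ is isomorphic to the identity. So $\cS_n^N$ is monoidal. By Lemma~\ref{lem:D} the $q^mM_\mu$ are pairwise non-isomorphic in $\cD$ and have only scalar endomorphisms. Each $\langle\Gamma\rangle$ is compact, so it is a finite sum of them by Theorem~\ref{thm:main}.

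All multiplicities in \eqref{capD} and \eqref{vertexD} are finite. Comparing them gives \eqref{capK} and \eqref{vertexK}, because
\[
\frac{q^{2-N+c}-q^{N-c}}{1-q^2}=[a;c].
\]
In the same way \eqref{wheelsD}, glued into any graph, gives the relations \eqref{KV}. So our map is a well defined algebra homomorphism.

By \eqref{four} and \eqref{three}, the planes in the support of $Z(X*M_\nu)$ arise from diagrams $\la\le\nu$ by doing nothing, by applying $s$, or by capping and inserting a cup. The last operation does not increase $\ell$. So \eqref{vertexK} only involves $C_\la$ with $\ell(\la)\le\ell(\nu)$, together with $C_{s\nu}$, with coefficient $1$, if $s\nu>\nu$. Hence $\Gamma_\mu$ maps to $C_\mu$ plus terms of smaller length. Thus every $M_\mu$ lies in $\cS^N_n$, and our map is bijective.
\end{proof}

\section{The Kazhdan--Lusztig basis and positivity}
The coefficients in \eqref{capK} and \eqref{vertexK} are elements of $\mQ(q)[a^{\pm1}]$ which do not depend on $N$. Iterating \eqref{vertexK} and the insertion of cups expresses the $\Gamma_\mu$ through the $C_\la$ by a unitriangular matrix over this ring. We invert it to \emph{define} a basis $(C_\mu)$ of $\BMW_n$ for generic $a$. An identity in $\BMW_n$ holds if it holds at $a=q^{N-1}$ for all large even $N$. So \eqref{capK} and \eqref{vertexK} remain valid.

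\begin{theorem}[Kazhdan--Lusztig basis]\label{thm:KL}
The linear forms defined by $f_\la(C_\mu)=p_{\la,\mu}$ are the unique ones with $f_\omega(\Gamma_\mu)=\delta_{\omega,\mu}$ and with $f_\la=-f_{s\la}\circ g_s^{-1}$ whenever $\la\in\mB_n$ and $s\la>\la$. The element $C_\mu$ is the unique bar invariant element with $f_\la(C_\mu)\in\delta_{\la,\mu}+q\mZ[q]$ for all $\la$.
\end{theorem}

\begin{proof}
The condition on $f_\omega$ holds by unitriangularity. Let $\la\in\mB_n$ and $s\la>\la$. Then both orbits lie in the open set $\Omega\setminus\Omega^s$. So $p_{s\la,\mu}=0$ for all orbits $\mu$ outside this set, and in particular $f_{s\la}\circ e_s=0$. By \eqref{vertexK} and Proposition~\ref{prop:step}, $f_{s\la}(b_sC_\nu)$ is the coefficient of $\Delta_{s\la}$ in $q^{-\ell(\nu)-1}\ch B_s\tI_\nu$. By Proposition~\ref{prop:hom} this means
\[
f_{s\la}\circ b_s=f_\la+q^{-1}f_{s\la}.
\]
Since $g_s^{-1}=q^{-1}+qe_s-b_s$, the recursion follows. It determines all $f_\la$ by Lemma~\ref{lem:orbits}(3).

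The coefficients in \eqref{vertexK} are bar invariant by the self-duality of $Z(X*M_\nu)$. Graphs are bar invariant, hence so are the $C_\mu$. If $C$ is a second element with the stated properties, then $C-C_\mu=\sum r_\la C_\la$ with $r_\la\in q\mZ[q]$, because $(p_{\la,\mu})$ is unitriangular over $\mZ[q]$. The $r_\la$ are also bar invariant, so they vanish.
\end{proof}

\begin{theorem}[Positivity]\label{thm:pos}
In the bases $(C_\mu)$, the matrix coefficients of caps, of juxtaposition and of the multiplication lie in the semiring generated by $q^{\pm1}$ and the $[a;c]$, $c\ge0$. Rotation permutes the $C_\mu$.
\end{theorem}

\begin{proof}
For caps this is \eqref{capK}. Tensor products and rotations of graph objects are graph objects. By Theorem~\ref{thm:main} and Lemma~\ref{lem:recognize}, $M_\mu\otimes M_\nu$ is therefore a Soergel module, and so is the rotation of $M_\mu$. The first fact settles juxtaposition, and hence the multiplication. The rotation of $M_\mu$ is indecomposable, so it is a shift of some $M_\la$. Its support shows that $\la$ is the rotated diagram, and self-duality shows that the shift is zero.
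\end{proof}

\begin{ex}
The basis of $\BMW_2$ is $1,e,b$. In the usual generators of $\BMW_3$, Lemma~\ref{lem:wheels} gives
\[
C_\omega=b_1b_2b_1-b_1-e_1b_2-b_2e_1-[a;3]\,e_1 .
\]
Modulo the $e_i$ this is the Kazhdan--Lusztig element of the longest permutation.
\end{ex}

\begin{remark}
The diagrams with sources $1,\dots,n$ are the permutations. They fill the open orbit of the stabilizer of $V^*$, so for them the $p_{\la,\mu}$ are the Kazhdan--Lusztig polynomials of the symmetric group. All our coefficients lie in $\mZ[q^{\pm1},a^{\pm1},[a;0]]$. Setting $q=a=1$ and $[a;0]=\delta-1$ therefore gives a basis of the Brauer algebra $\mathrm{Br}_n(\delta)$. Its structure constants are polynomials with non-negative coefficients in $\delta-1,\delta-2,\dots$.
\end{remark}

\section{Appendix}

\subsection{Proof of Proposition~\ref{prop:hom}}\label{app:hom}
We use adjunction, as in \cite{Soergel}. The new point is that four planes can meet in codimension one, so the dependence on the total order needs care.

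Let $\pp$ be a prime of height one of $\tR$ which lies on several planes. Then it is given on each of them by $t_i=t_j$, $t_i=0$ or $t_i=-t_j$. In the first two cases there are exactly two planes, and they are comparable by Lemma~\ref{lem:orbits}(4).

In the third case there are four planes, obtained by exchanging the positions of $t_i,-t_j$ and those of $t_j,-t_i$. The completed local ring is
\[
\mathsf O[y,y']\big/\big(y(y-z),\,y'(y'-z)\big),
\]
where $\mathsf O$ is a discrete valuation ring with uniformizer $z=t_i+t_j$. The four planes form a square, and by Lemma~\ref{lem:orbits}(4) the closure order refines a product order on it. To each face of the square, whether a vertex, an edge or the whole square, belongs the ring of the union of its planes. Call a lattice \emph{tame} if its completion at every such prime is a direct sum of these face rings.

\emph{Lattices supported on $\mB_n$ are tame.} In a diagram from $\mB_n$, the first of the four positions is a source and the last is a target. So these diagrams occupy at most an edge of the square. A torsion free module over a node is a direct sum of copies of the node and of its two branches.

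\emph{The functor $B_s$ preserves tameness.} If $x_s\ne x_{s+1}$ at $\pp$, the completion of $B_s\cN$ at $\pp$ is the sum of the completions of $\cN$ at $\pp$ and at $s\pp$. Otherwise $s$ is one of the two exchanges. Then $B_s$ sends a face ring to copies of the ring of the smallest $s$-stable face containing it.

\emph{For a tame filtered lattice, $\cN_{[\la]}$ is independent of the order.} For a face ring, the subquotient at a vertex is $z^k\mathsf O$, where $k$ is the number of edges of the face going up from this vertex. So the modules $\cN_{[\la]}$ for two orders agree in codimension one. If they are free for the first order, they contain those for the second. The sums of their Hilbert series agree, so they are equal.

\emph{If $\cN$ is tame and filtered, so is $B_s\cN$, and $\ch B_s\cN=q\,\mathsf b_s\ch\cN$.} Choose an order in which each pair $\la<s\la$ is consecutive. Both planes have the same image in $\operatorname{Spec}(R^s\otimes S)$, and $R^s\otimes S$ maps onto $R_\la$. So the subquotient $\cN'$ of $\cN$ belonging to the pair is, as an $R^s\otimes S$-module, free over $R_\la$ of rank $r=r_\la+r_{s\la}$. Therefore
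\[
B_s\cN'=R_\la[y]\big/\big((y-x_s)(y-x_{s+1})\big)\otimes_{R_\la}\cN' .
\]
Its submodule on $\la$ is free of rank $q^2r$, and its quotient on $s\la$ is free of rank $r$. Since $B_s$ is exact, the assertion follows.

The lattice $\tI_{\la_0}=R_{\la_0}$ is tame, hence so are all $\tI_\mu$. This gives the first formula of the proposition. We prove the second for all tame filtered $\cN$, by induction on $\ell(\mu)$. For $\mu=\la_0$ we have $\Hom(R_{\la_0},\cN)=\cN_{[\la_0]}$. If the formula holds for $\tI_\nu$, then the corresponding formula for $B_s\tI_\nu$ follows from
\[
\Hom(B_s\tI_\nu,\cN)\cong\Hom(\tI_\nu,q^{-2}B_s\cN)
\]
and the self-adjointness of $\mathsf b_s$. For $s\nu>\nu$, the lattice $q^{-\ell(s\nu)}B_s\tI_\nu$ is the sum of $q^{-\ell(s\nu)}\tI_{s\nu}$ and of lower terms $q^{-\ell(\la)}\tI_\la$. Their multiplicities are invariant under $q\mapsto q^{-1}$. Subtracting these terms gives the formula for $s\nu$. \qed

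\subsection{Proof of Lemma~\ref{lem:wheels}}\label{app:wheels}
Write the wheel $W_m$ as $X*M$. Gluing the legs $s,s+1$ of $M$ gives $W_{m-1}$. So Lemma~\ref{lem:vertex} and \eqref{circle} determine $K_m$ and $L_m$. They also show that $(1-q)^mh(Z_m)$, for $m=1,2,3$, equals
\[
1+q^2,\qquad 1+q+3q^2+q^3+q^4,\qquad 1+2q+6q^2+6q^3+6q^4+2q^5+q^6 .
\]
These are the values for the asserted direct sums. Let $e$ be the product of the generators of the vertices. It is flat by Lemma~\ref{lem:flat}, and lies in $Z_m$ for degree reasons. Thus $Ae$ is a quotient of $Y_m$.

\emph{The case $m=1$.} The map $\pi_I$ sends $e$ to the generator of $\alpha$, so $Z_1=\alpha\oplus\ker\pi_I$. By \eqref{four}, $\iota_E$ embeds $q^2\alpha$ in $\ker\pi_I$, and the Hilbert series agree.

\emph{The case $m=2$.} Here $M=X$ and $M_\cup\cong q^2O_2$. Let $e'$ be the product of $v$ and the generator of $M_\cup$. By the case $m=1$ it generates a quotient of $q^2O_2$. Consider the map
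\[
X\oplus q^2X\oplus q^2O_2\to Z_2
\]
given by $e$, $\iota_I$ and $e'$, and let $(m_1,m_2,m_3)$ be in its kernel. The map $\pi_E$ kills the image of $\iota_I$, and sends $e,e'$ to generators of the two summands of $\alpha\otimes Z_1$. So $m_3=0$, and $m_1$ vanishes on the plane of $O_2$. The map $\pi_P$ also kills the image of $\iota_I$. By \eqref{generic} it shows that $m_1$ vanishes on the other two planes. Hence $m_1=0$. Finally $\pi_I\iota_I=\beta$ acts on $M$ as $x_{s+1}-x_s$, which is injective. So $m_2=0$. Our map is injective, and thus bijective.

We note that $\beta e=\iota_I\pi_Ie+\iota_E\pi_Ee$, and that there is no non-zero map $O_2\to X$ of degree zero. Hence the projection $\operatorname{pr}\colon Z_2\to q^2X$ sends $ue$ to a generator.

\emph{The case $m=3$.} The variables of the three inner edges differ by signs and by boundary variables. So $Z_3$ does not depend on which edge is glued last, and we may treat the three vertices symmetrically. At the $j$-th vertex consider the maps
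\[
i_j\colon q^2D_j=q^2\alpha\otimes Ae\xrightarrow{\ \iota_E\ }Z_3,\qquad p_j\colon Z_3\xrightarrow{\ \pi_E\ }\alpha\otimes Z_2\xrightarrow{\ \operatorname{pr}\ }q^2D_j .
\]
By the last observation $p_ji_j$ is invertible. For $j\ne k$ we have $p_ji_k=0$, since $D_j$ is not a quotient of $D_k$. So $\bigoplus_jq^2D_j$ splits off. The complement $\bigcap_j\ker p_j$ contains $e$ and has the Hilbert series of $Y_3$.

It remains to see that $e$ is non-zero on every plane $\la$. For the plane of $O_3$ this follows by applying $\pi_E$. Any other $\la$ has no cup at one of the vertices, say at $s$. The tree $M=X*X$ is generated by its flat vector. By Lemma~\ref{lem:X} it is supported on the nine diagrams with exactly one arc joining the legs of its two vertices. The legs $s$ and $s+1$ belong to different vertices of the tree, so $\la$ or $s\la$ is among these nine. By \eqref{generic}, $e$ is non-zero on $\la$. \qed

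\end{document}
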